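# A noncommutative Kato–Rosenblum theorem and the trace-class problem for irreducible operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the irreducible operators are not dense in $B(H)$ in the trace norm. In fact, every trace-class perturbation of Voiculescu's circular operator, of any size, contains the circular operator as a direct summand. This follows from a Kato–Rosenblum theorem for noncommuting tuples, which holds in semifinite factors. We deduce exactly which normed ideals of a properly infinite semifinite factor admit Halmos's density theorem. We also prove a general positive density criterion, and determine which operators with free, atomless real and imaginary parts are trace-norm limits of irreducible operators.

## 1. Introduction

Hilbert spaces are separable and von Neumann algebras have separable predual. An element of a factor $\mathcal M$ is *irreducible* if it commutes with no projection of $\mathcal M$ other than $0$ and $1$.

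### Previous results

Halmos [Ha] proved in 1968 that the irreducible operators are norm dense in $B(H)$. They are also dense in the Hilbert–Schmidt norm [Ha] and in every Schatten $p$-norm with $p>1$ [He, Lemma 4.33].

Now let $(\mathcal M,\operatorname{Tr})$ be a properly infinite semifinite factor. A *normed ideal* $\mathcal K_\Phi$ is a two-sided ideal that is complete in a unitarily invariant norm $\Phi$ dominating a multiple of the operator norm. It is required to lie between the ideal of operators with finite-trace range projection and the norm closure of that ideal. Shi [Sh, Theorem 3.5] proved that the irreducible operators are $\Phi$-dense in $\mathcal M$ if
$$\Phi(e)/\operatorname{Tr}(e)\to0\quad\text{as }\operatorname{Tr}(e)\to\infty\qquad(e\text{ a finite projection}).\tag{1}$$
He showed that (1) is not needed to approximate normal operators, and asked whether it can always be dropped [Sh, Problem 1.2].

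For $B(H)$ this is the long-standing question of whether the irreducible operators are dense in the trace norm. The best previous results are due to Fang, Jiang, Ma, Shen, Shi and Wang [FJ+]. They show that $T$ is a trace-norm limit of irreducible operators in several cases, including these:

- $W^*(T)$ is finite of type I, or is of type II$_1$ with nontrivial centre;
- $W^*(T)$ is a factor and $W^*(\operatorname{Re}T)$ is not diffuse;
- $W^*(T)$ is a II$_1$ factor in which $W^*(\operatorname{Re}T)$ is a Cartan subalgebra.

They also prove that density is equivalent to their Conjecture 1.1: every generator of a II$_1$ factor has arbitrarily small trace-class perturbations that are direct sums of irreducible operators.

### New results

We answer these questions in the negative. Let $l_1,l_2$ be the left creation operators on the full Fock space over $\mathbb C^2$. The operators $s_j=l_j+l_j^*$ are free semicircular elements and generate a II$_1$ factor in standard form [VDN]. The *circular operator* is $c=s_1+is_2$.

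**Theorem A.** *For every trace-class operator $K$, the operator $c+K$ has a direct summand unitarily equivalent to $c$. In particular, $c+K$ is neither irreducible nor a direct sum of irreducible operators.*

**Theorem B.** *For a normed ideal $\mathcal K_\Phi$ in a properly infinite semifinite factor $\mathcal M$, the following are equivalent.*

1. *Condition (1) holds.*
2. *For every $x\in\mathcal M$ and $\varepsilon>0$ there is $K\in\mathcal K_\Phi$ with $\Phi(K)<\varepsilon$ and $x+K$ irreducible.*
3. *For every $x\in\mathcal M$ there is $K\in\mathcal K_\Phi$ with $x+K$ irreducible.*

Both theorems come from a stability result. By the Kato–Rosenblum theorem [Ka, Ro], a self-adjoint operator with purely absolutely continuous spectrum is a direct summand of each of its self-adjoint trace-class perturbations. The extensions known to me concern a single operator [LSSW] or commuting tuples [V1, BV, Li]. We prove one for noncommuting tuples.

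Let $\mathcal A$ be a von Neumann algebra with a faithful normal tracial state. Suppose it is generated by $X=(X_1,\dots,X_n)$, where each $X_i$ is self-adjoint or unitary. Let $H=L^2(\mathcal A)$, let $\Omega$ be the trace vector, and let $P$ be the projection onto $\mathbb C\Omega$.

**Definition.** An *admissible dual system* for $X$ consists of $D_1,\dots,D_n\in B(H)$ such that
$$[D_i,X_j]=\delta_{ij}P,\qquad D_i^*\Omega\in\overline{W^*(X_i)\Omega}.$$

Up to normalization, the first condition is Voiculescu's definition of a dual system [V2]. Section 2 shows that admissible dual systems exist for free families with bounded densities, for semicircular perturbations of arbitrary self-adjoint tuples, and for all $q$-Gaussian tuples.

**Theorem C.** *Suppose that $X$ has an admissible dual system. Let $N$ be a semifinite factor, and give $\mathcal M=B(H)\bar\otimes N$ the tensor product trace. Let $Y_1,\dots,Y_n\in\mathcal M$ satisfy*
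$$\|Y_i-X_i\otimes1\|_1<\infty,$$
*with $Y_i$ self-adjoint if $X_i$ is self-adjoint and unitary otherwise. Then there is an isometry $V\in\mathcal M$ such that*
$$Y_iV=V(X_i\otimes1),\qquad Y_i^*V=V(X_i^*\otimes1)\qquad(1\le i\le n).$$

For example, a unitary representation of the free group $\mathbb F_n$ that differs from the regular representation by trace-class operators on the generators contains the regular representation. For $n=1$, Theorem C recovers the classical statement above for bounded operators of uniform multiplicity.

Our last theorem locates the obstruction. For $d\in(0,\infty]$, let $c^{(d)}$ be the image of $c$ in the normal representation of $W^*(c)$ of von Neumann dimension $d$.

**Theorem D.** *Let $T=A+iB$ act on an infinite-dimensional Hilbert space, with $A,B$ self-adjoint. Write $\overline{\mathrm{IR}}$ for the trace-norm closure of the irreducible operators.*

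*(a) If $T\notin\overline{\mathrm{IR}}$, then the unital C\*-algebra generated by $T$ in the Calkin algebra has a tracial state under which the distribution of $A$ has a bounded density.*

*(b) Suppose $A$ and $B$ are free, with atomless distributions, under a faithful normal tracial state on $W^*(T)$. If both distributions have bounded densities, then every trace-class perturbation of $T$ is reducible. Otherwise $T\in\overline{\mathrm{IR}}$.*

*(c) Let $T=c^{(d)}\oplus F$, where $F$ is a $k\times k$ matrix. If $d>k$, then every trace-class perturbation of $T$ has $c^{(d-k)}$ as a direct summand. If $d\le k$, then $T\in\overline{\mathrm{IR}}$.*

### Method

For a dense class of finite-rank perturbations, the intertwining equation reduces to $r$ linear equations in $r+1$ unknowns over a finite von Neumann algebra, so it has a solution. The main difficulty is to keep these solutions from vanishing in the limit. We do this with a non-positive trace that plays the role of an Euler characteristic.

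Inverting a commutator to construct intertwiners goes back to Friedrichs [Fr]. The combination of dual systems with von Neumann dimension, and the pairing with $JD_i^*J$ below, are inspired by [CS, MSY].

## 2. Examples of admissible dual systems

**Example 1: free families with bounded densities** (cf. [V2]). Suppose the $X_i$ are $*$-free, and each distribution $\mu_i$ has a bounded density $w_i$ on $\mathbb R$ or $\mathbb T$. On $L^2(\mathbb R)$ put
$$Gf(s)=\text{p.v.}\int\frac{f(t)}{t-s}\,dt.$$
On $L^2(\mathbb T)$ put $Gz^k=z^{k-1}$ for $k\ge1$ and $Gz^k=0$ for $k\le0$.

Identify $L^2(\mu_i)$ with $L^2(\{w_i>0\})$ by $f\mapsto f\sqrt{w_i}$. Then $d_i=\sqrt{w_i}\,G\sqrt{w_i}$ is bounded, and $[d_i,X_i]$ is the projection onto the constants of $L^2(\mu_i)$.

The free product Hilbert space factors as $H=H_i\otimes L^2(\mu_i)$, where $H_i$ is spanned by $\Omega$ and the reduced words whose last letter does not have index $i$. For $j\ne i$, the operator $X_j$ acts only on the first factor. The same holds for $X_i$ on $(H_i\ominus\mathbb C\Omega)\otimes L^2(\mu_i)$, while on $\Omega\otimes L^2(\mu_i)$ it acts on the second factor. Hence $D_i=1\otimes d_i$ is an admissible dual system.

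This covers free semicircular families and the generators of the regular representation of $\mathbb F_n$. It is the only example needed for Theorems A, B and D.

**Example 2: semicircular perturbations.** Let $X_i=X_i^0+\varepsilon s_i$, where $X^0$ is any self-adjoint tuple and $(s_i)$ is a semicircular family free from it. On $L^2(W^*(s_i))$ we have $s_i=l+l^*$, where $l$ is a unilateral shift with $l^*1=0$. Apply the construction of Example 1 with $d_i=-l/\varepsilon$, and compress to $L^2(W^*(X))$. This gives a dual system with $D_i^*\Omega=0$.

**Example 3: Lipschitz conjugate variables.** Let $X$ be self-adjoint and algebraically free, with trace $\tau$ and free difference quotients $\partial_j$. Suppose that $\xi_j=\partial_j^*(1\otimes1)$ exists, lies in the domain of $\overline{\partial_j}$, and that $\overline{\partial_j}\xi_j$ is bounded. This holds for $q$-Gaussian tuples for all $-1<q<1$ [MS, Theorem 1.1]. We use a variant of a computation of Dabrowski [Da].

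On polynomials, $L=(\mathrm{id}\otimes\tau)\partial_j$ satisfies $[L,X_i]=\delta_{ij}P$ and $L1=0$. Polynomials lie in the domain of $L^*$, and $L^*x=\partial_j^*(x\otimes1)$ [V2]. Since $PL^*=0$, each $X_i$ is symmetric for the form $\langle L^*x,L^*y\rangle$. Therefore
$$\|L^*x\|_2^2=\langle L^*(x^*x),\xi_j\rangle=\langle x^*x\otimes1,\overline{\partial_j}\xi_j\rangle\le\|\overline{\partial_j}\xi_j\|\,\|x\|_2^2.$$
So the operators $D_j=-L^*$ form a bounded dual system with $D_j^*\Omega=0$.

## 3. A trace

In Sections 3–5 we use the setting of Theorem C. We write $X_i,D_i,P$ also for their tensor products with $1_N$. Put
$$R=\mathcal A'\bar\otimes N,\qquad \tau(y)=\operatorname{Tr}(PyP)\quad(y\in R_+).$$
Then $R$ is the relative commutant of $X$ in $\mathcal M$, and $\tau$ is a faithful normal semifinite trace on $R$.

Let $J$ be the canonical conjugation of $H$, and write $S^t=JS^*J$ for $S\in B(H)$. Put $Z_i=D_i^t\otimes1$.

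*Throughout Sections 3 and 4 the trace of $N$ is finite*, though not necessarily normalized. Thus $\operatorname{Tr}(P)=\tau(1)<\infty$.

On the algebra $\mathcal D=\{S\in\mathcal M:\|[S,X_i]\|_1<\infty\text{ for all }i\}$ define
$$\chi(S)=\operatorname{Tr}(PS)-\sum_i\operatorname{Tr}([S,X_i]Z_i).$$
Clearly $\chi=\tau$ on $R$. Let $\mathcal E\subset\mathcal D$ be the linear span of $R$ and the sets $RD_iR$.

**Lemma 1.** *The space $\mathcal E$ is closed under adjoints, and $\chi(ST)=\chi(TS)$ for all $S,T\in\mathcal E$.*

*Proof.* For $a\in\mathcal A\cup\mathcal A'$ we have $a^t\Omega=a\Omega$, so $a^tP=aP$ and $Pa^t=Pa$.

The operator $D_i^*$ commutes with $X_j$ for $j\ne i$. If $X_i$ is self-adjoint, then $[D_i^*,X_i]=-P$, so $D_i^*+D_i\in\mathcal A'$. If $X_i$ is unitary, then $[D_i^*,X_i]=X_iPX_i=X_i^tPX_i^t$, so $D_i^*-X_i^tD_iX_i^t\in\mathcal A'$. Thus $\mathcal E^*=\mathcal E$.

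The value of $\chi$ on a word in the $D_i$ and elements of $R$ is $\sigma$-weakly continuous in each $R$-variable separately. On elementary tensors, $\chi$ is the product of the corresponding functional for $N=\mathbb C$ and the trace of $N$. It therefore suffices to prove the trace identity for $N=\mathbb C$.

Write $\omega(S)=\langle S\Omega,\Omega\rangle$. Transposition is an anti-automorphism preserving $\omega$, so
$$\omega(aSb)=\omega(b^tS^ta^t)=\omega(bS^ta)\qquad(a,b\in\mathcal A',\ S\in B(H)).\tag{2}$$

*Step 1: $\chi(aS)=\chi(Sa)$ for all $a\in\mathcal A'$ and $S\in\mathcal D$.* The elements $a\in\mathcal A'$ with this property form a $\sigma$-weakly closed unital algebra, which contains the inverse of each of its invertible elements. So it suffices to consider $a=X_j^t$. In that case $[Z_i,a]=[X_j,D_i]^t=-\delta_{ij}P$, and
$$\chi([a,S])=\omega([X_j,S])-\sum_i\operatorname{Tr}([S,X_i][Z_i,a])=\omega([X_j,S])+\omega([S,X_j])=0.$$

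*Step 2.* By Step 1, it remains to show that $\chi(D_iaD_jb)$ is unchanged when $(i,a)$ and $(j,b)$ are exchanged, for $a,b\in\mathcal A'$. Put $G=aD_jb$ and $\zeta=D_i^*\Omega$. The definition of $\chi$ gives
$$\chi(D_iaD_jb)=\big(\langle G\Omega,\zeta\rangle-\langle GJ\zeta,\Omega\rangle\big)-\omega(bZ_jD_ia).$$
By (2), $\omega(bZ_jD_ia)=\omega(aZ_iD_jb)$, so the last term has the required symmetry.

The bracket is continuous in $\zeta$. By admissibility, $\zeta$ is a limit of vectors $f^*\Omega$, where $f$ is a polynomial in $X_i$ (a Laurent polynomial in the unitary case). For such a vector the bracket equals $-\omega([G,f])$.

If $i\ne j$, this vanishes. If $i=j$, the Leibniz rule gives $[D_i,f]=\sum_{r,s}\gamma_{rs}X_i^rPX_i^s$, where
$$\sum_{r,s}\gamma_{rs}x^ry^s=\frac{f(x)-f(y)}{x-y}.$$
Since $\gamma_{rs}=\gamma_{sr}$, the expression
$$\omega([G,f])=\sum_{r,s}\gamma_{rs}\,\omega(aX_i^r)\,\omega(bX_i^s)$$
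is symmetric in $a$ and $b$. ∎

## 4. Finite-rank perturbations

Choose $a_k\in\mathcal A'$ such that $(a_k\Omega)$ is an orthonormal basis of $H$, and put $F_m=\sum_{k\le m}a_kPa_k^*$. Then $F_m\uparrow1$ and $F_m\mathcal MF_m\subset\operatorname{span}RPR$. In particular, $\operatorname{span}RPR$ is dense in $L^1(\mathcal M)$.

The map $y\mapsto Py$ extends to an isometry $L^2(R,\tau)\to L^2(\mathcal M)$. Since $P\mathcal MP=P(1\otimes N)$, we have $PSF_m\in PR$ for every $S\in\mathcal M$. Hence $PS$ lies in the range of this isometry. Let $\theta(S)\in L^2(R,\tau)$ be its preimage. For $y\in R$ and $S,T\in\mathcal M$,
$$\theta(y)=y,\qquad\theta(Sy)=\theta(S)y,\qquad\operatorname{Tr}(PST^*)=\tau(\theta(S)\theta(T)^*).\tag{3}$$
On bounded sets, $\theta$ is continuous from the $\sigma$-weak topology to the weak topology. We regard elements of $L^2(R,\tau)$ as operators affiliated with $R$.

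For a tuple $Y$ as in Theorem C, let
$$\mathcal I(Y)=\{W\in\mathcal M:Y_iW=WX_i\text{ for all }i\}.$$
Since $X_i$ and $Y_i$ are both self-adjoint or both unitary, each such $W$ also intertwines their adjoints. Consequently $\mathcal I(Y)R\subset\mathcal I(Y)$ and $\mathcal I(Y)^*\mathcal I(Y)\subset R$, while $\mathcal I(Y)\mathcal I(Y)^*$ commutes with $Y$. The partial isometry in the polar decomposition of an element of $\mathcal I(Y)$ again belongs to $\mathcal I(Y)$.

**Proposition 2.** *Suppose that $K_i=Y_i-X_i$ lies in $\operatorname{span}RPR$ for each $i$. Put*
$$\rho=P+\sum_i[K_i,Z_i].$$
*Then there is an isometry $V\in\mathcal I(Y)$ such that*
$$\operatorname{Tr}(\rho VyV^*)=\tau(y)\qquad(y\in R).\tag{4}$$

*Proof.* Write
$$K_i=\sum_{\alpha:\,i(\alpha)=i}b_\alpha Pc_\alpha,$$
where $\alpha$ ranges over $\{1,\dots,r\}$ and $b_\alpha,c_\alpha\in R$. For a column $x=(x_0,\dots,x_r)$ over $R$, set
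$$W=x_0+\sum_{\beta=1}^r b_\beta D_{i(\beta)}x_\beta\in\mathcal E.$$
Then $[W,X_i]=\sum_{i(\alpha)=i}b_\alpha Px_\alpha$. Thus $[W,X_i]=K_iW$ for all $i$, that is, $W\in\mathcal I(Y)$, provided that
$$x_\alpha=\theta(c_\alpha W)=c_\alpha x_0+\sum_\beta\theta(c_\alpha b_\beta D_{i(\beta)})x_\beta\qquad(1\le\alpha\le r).\tag{5}$$

After adding a zero row, (5) reads $Cx=0$, where $C\in L^2(M_{r+1}(R))$ has left support at most $1-e_{00}$. Its left and right supports are equivalent, and $M_{r+1}(R)$ is finite. So $e_{00}$ is equivalent to a subprojection of the kernel projection of $C$. A partial isometry implementing this equivalence is a column $x$ that solves (5) and satisfies $\sum_{\alpha=0}^r x_\alpha^*x_\alpha=1$.

Let $e\in R$ be the kernel projection of the resulting $W$. By (5), $x_\alpha e=\theta(c_\alpha We)=0$ for $\alpha\ge1$. Then also $x_0e=We=0$, so $e=0$. Hence $W=V|W|$ with $V\in\mathcal I(Y)$ an isometry.

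If $S\in\mathcal M$ commutes with $Y$, then $[S,X_i]=[K_i,S]$, and so $\chi(S)=\operatorname{Tr}(\rho S)$. Apply this to $S=WyW^*$ with $y\in R$. By Lemma 1,
$$\operatorname{Tr}(\rho V|W|y|W|V^*)=\chi(WyW^*)=\chi(W^*Wy)=\tau(|W|y|W|).$$
Since $|W|\in R$ is injective, $|W|R|W|$ is $\sigma$-weakly dense in $R$. This proves (4). ∎

## 5. Proof of Theorem C

### Approximation

Choose finite-trace projections $g_m\uparrow1$ in $N$, with $g_m=1$ if $N$ is finite. Put $G_m=1\otimes g_m$ and $Q_m=F_mG_m$. Write $K_i=Y_i-X_i$.

If $X_i$ is self-adjoint, set $Y_i^{(m)}=X_i+Q_mK_iQ_m$.

If $X_i$ is unitary, write $Y_iX_i^*=\exp(\mathrm iL_i)$ with $L_i=L_i^*$ and $\|L_i\|\le\pi$. Then $\|L_i\|_1\le\frac\pi2\|K_i\|_1$. Set $Y_i^{(m)}=\exp(\mathrm iQ_mL_iQ_m)X_i$.

In both cases $K_i^{(m)}=Y_i^{(m)}-X_i$ tends to $K_i$ in $\|\cdot\|_1$; in the unitary case this follows from Duhamel's formula. Moreover $K_i^{(m)}\in\operatorname{span}R_mPR_m$, where $R_m=G_mRG_m$; in the unitary case this uses $PX_i=PX_i^t$.

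If $W_m\in\mathcal I(Y^{(m)})$ is a bounded sequence, then $\|Y_iW_m-W_mX_i\|_1\to0$. So every $\sigma$-weak cluster point of $(W_m)$ lies in $\mathcal I(Y)$.

### Case 1: $N$ is finite

Proposition 2 gives isometries $V_m\in\mathcal I(Y^{(m)})$ with
$$\operatorname{Tr}(\rho_mV_myV_m^*)=\tau(y)\qquad(y\in R),\tag{6}$$
where $\rho_m\to\rho=P+\sum_i[K_i,Z_i]$ in $\|\cdot\|_1$.

Take a maximal family of nonzero partial isometries in $\mathcal I(Y)$ with mutually orthogonal initial projections and mutually orthogonal final projections. Let $V$ be its sum, and put $p=V^*V\in R$. We must show that $p=1$. Suppose instead that $\gamma=\tau(1-p)>0$.

By maximality, $(1-VV^*)\mathcal I(Y)(1-p)=0$. Let $z$ be the central support of $1-p$ in $R$. Since $\mathcal I(Y)$ is a right $R$-module,
$$(1-VV^*)\mathcal I(Y)z=0.\tag{7}$$

The right support of $zp\,\theta(V^*V_m)$ lies under $z$ and has trace at most $\tau(zp)$. Let $q_m$ be its complement in $z$. Then
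$$q_m\le z,\qquad\tau(q_m)\ge\gamma,\qquad p\,\theta(V^*V_m)q_m=0.\tag{8}$$

*Claim: $V_mq_mu_m\to0$ $\sigma$-weakly for every bounded sequence $(u_m)$ in $R$.*

A cluster point $W$ lies in $\mathcal I(Y)z$, so $W=VV^*W$ by (7). Also $V^*W\in pR$, so $V^*W=p\,\theta(V^*W)$. By (3) and the continuity of $\theta$, this element is a weak cluster point of $p\,\theta(V^*V_m)q_mu_m$, which is zero by (8). Hence $W=0$, proving the claim.

For $b\in R$, polar decomposition gives contractions $u_m\in R$ such that
$$\|\theta(bV_m)q_m\|_1=\tau(\theta(bV_m)q_mu_m)=\operatorname{Tr}(PbV_mq_mu_m).$$
By the claim, this tends to $0$.

Choose $\rho'=\sum_{k=1}^r c_kPb_k$, with $b_k,c_k\in R$, such that $\|\rho-\rho'\|_1<\gamma/2$. Put $\zeta_{k,m}=\theta(b_kV_m)q_m$. Choose positive numbers $\varepsilon_m\to0$ with $\|\zeta_{k,m}\|_1\le\varepsilon_m^2$ for all $k$. The projections
$$f_m=q_m\wedge\bigwedge_{k=1}^r1_{[0,\varepsilon_m]}(|\zeta_{k,m}|)$$
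satisfy $\tau(f_m)\ge\gamma-r\varepsilon_m$ and $\|\theta(b_kV_m)f_m\|\le\varepsilon_m$. By (3),
$$\operatorname{Tr}(\rho'V_mf_mV_m^*)=\sum_k\tau\big(\theta(b_kV_m)f_m\,\theta(c_k^*V_m)^*\big)\longrightarrow0,$$
because the elements $\theta(c_k^*V_m)$ are bounded in $L^2$. Now (6) gives
$$\gamma-r\varepsilon_m\le\tau(f_m)\le\|\rho_m-\rho'\|_1+o(1)\le\gamma/2+o(1).$$
This is a contradiction. Hence $p=1$.

### Case 2: $N$ is infinite

Put $\delta=\sup_m\|\sum_i[K_i^{(m)},Z_i]\|_1<\infty$. Apply Proposition 2 with $g_mNg_m$ in place of $N$. It gives an intertwining isometry $V_m'$ of $G_m\mathcal MG_m$ satisfying (4).

Multiplying $V_m'$ on the right by a unitary of $R_m$ preserves (4). Since $R_m$ is finite, we may therefore assume that $h_m=\theta(V_m')$ is positive. By (3) and (4),
$$|\tau((h_m^2-G_m)y)|\le\delta\|y\|\qquad(y\in R_m).$$
Since $(t-1)^2\le|t^2-1|$ for $t\ge0$, we obtain $\|h_m-G_m\|_2^2\le\delta$.

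Thus the isometries $V_m=V_m'+1-G_m\in\mathcal I(Y^{(m)})$ satisfy $\|P(V_m-1)\|_2^2\le\delta$. By lower semicontinuity, a cluster point $W\in\mathcal I(Y)$ satisfies the same bound. Its kernel projection $e\in R$ has
$$\tau(e)=\|Pe\|_2^2=\|P(1-W)e\|_2^2\le\delta.$$
So $e$ is finite. As $R$ is properly infinite, there is an isometry $u\in R$ with $uu^*=1-e$. The polar part of $Wu$ is the required isometry. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** Apply Theorem C and Example 1 with $N=\mathbb C$ and $Y=(s_1+\operatorname{Re}K,\ s_2+\operatorname{Im}K)$. The range of $V$ reduces $c+K$, and $V^*(c+K)V=c$.

The commutant of $W^*(c+K)$ therefore has a corner isomorphic to the II$_1$ factor $W^*(c)'$. For a direct sum of irreducible operators, this commutant would be atomic. ∎

**Proof of Theorem B.** The implication 1⇒2 is [Sh, Theorem 3.5], and 2⇒3 is trivial.

Suppose that (1) fails, so that $\alpha=\limsup\Phi(e)/\operatorname{Tr}(e)>0$. We first show that $\mathcal K_\Phi\subset L^1(\mathcal M)$, using the standard inequality $\Phi(axb)\le\|a\|\Phi(x)\|b\|$ [Sh, Lemma 2.5].

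Fix a nonzero finite projection $f$. Every finite projection $e$ is a sum of at most $\operatorname{Tr}(e)/\operatorname{Tr}(f)+1$ projections subequivalent to $f$. The triangle inequality, with $\operatorname{Tr}(e)\to\infty$, gives $\Phi(f)\ge\alpha\operatorname{Tr}(f)$.

Next let $y=\sum_{j=1}^k\lambda_je_j$, where $\lambda_j\ge0$ and the $e_j$ are orthogonal, equivalent, finite projections. Averaging over unitaries that permute the $e_j$ cyclically gives
$$\Phi(y)\ge\Big(\frac1k\sum_j\lambda_j\Big)\Phi\Big(\sum_je_j\Big)\ge\alpha\operatorname{Tr}(y).$$
For $K\in\mathcal K_\Phi$, the number $\operatorname{Tr}|K|$ is the supremum of $\operatorname{Tr}(y)$ over such $y\le|K|$. Therefore $\Phi(K)\ge\alpha\|K\|_1$.

Write $\mathcal M=B(H)\bar\otimes N$, with $H$ the Fock space and $N$ a finite factor, and take $x=c\otimes1$. For any $K\in\mathcal K_\Phi$, Theorem C applies to the real and imaginary parts of $x+K$. If $e$ is a nontrivial projection in $W^*(c)'$, then $V(e\otimes1)V^*$ is a nontrivial projection of $\mathcal M$ commuting with $x+K$. So statement 3 fails. ∎

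## 7. Proof of Theorem D

### Multiplicities

Suppose that $X$ has an admissible dual system and generates a II$_1$ factor $\mathcal A$. Let $X^{(d)}$ be its image in the normal representation of dimension $d$.

For a tuple $Y$, consider the reducing subspaces on which $X_i\mapsto Y_i$ extends to a normal unital representation of $\mathcal A$. By polar decomposition of intertwiners, there is a largest such subspace, and it is invariant under $W^*(Y)'$. Its von Neumann dimension $m(Y)$ is therefore additive under direct sums.

**Corollary 3.** *If $X$ is self-adjoint and $Y$ is a self-adjoint trace-class perturbation of $X^{(d)}$, then $m(Y)\ge d$. Thus $X^{(d)}$ is a direct summand of $Y$.*

*Proof.* For $d\in\mathbb N\cup\{\infty\}$, this is Theorem C with $N$ of type I$_d$. Otherwise choose an integer $k>d$ and apply that case to $Y\oplus X^{(k-d)}$. It gives $m(Y)+k-d\ge k$. ∎

### Part (a)

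In this part $H$ denotes the space on which $T$ acts. Say that $T$ has property (U) if no tracial state as in (a) exists. This property is preserved by compact perturbations and by compression to subspaces of finite codimension. We must show that (U) implies $T\in\overline{\mathrm{IR}}$.

The use of an isolated eigenvalue, and of cyclic vectors for properly infinite algebras, follows [FJ+]. The new ingredient is the treatment of the finite part.

**Lemma 4.** *If $T$ has (U), then the pairs $(K,\xi)$ such that $\xi$ is cyclic for $W^*(T+K)$ are dense in $\mathcal C_1\times H$, where $\mathcal C_1$ is the trace class.*

*Proof.* For $\eta\in H$ and $\varepsilon>0$, the set
$$\{(K,\xi):\operatorname{dist}(\eta,W^*(T+K)\xi)<\varepsilon\}$$
is open, since the inequality is witnessed by a $*$-polynomial. By Baire's theorem it suffices to show that each such set is dense. As (U) is stable under perturbation, we need only approximate a pair $(0,\xi)$. Fix $\delta>0$.

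Let $\mathcal W=W^*(T)$, and let $E$ be the spectral measure of $A$. Write $1=z_\infty+z_a+z_c$ with central projections such that:

- $\mathcal Wz_\infty$ is properly infinite;
- $\mathcal Wz_a$ is a direct sum of matrix algebras;
- $\mathcal Wz_c$ is finite and has no minimal projections.

*Step 1. There are finitely many intervals $I_j$ (possibly points), vectors $\xi_j\in E(I_j)(1-z_\infty)H$, and noncommutative polynomials $p_j$, such that*
$$\sum_j|I_j|\le\delta,\qquad\Big\|(1-z_\infty)\eta-\sum_jp_j(A,B)\xi_j\Big\|<\varepsilon.\tag{9}$$

The vector $z_a\eta$ is a limit of finite sums of eigenvectors of $A$ in $z_aH$, so one-point intervals suffice for it.

Suppose $z_c\ne0$. The algebra $\mathcal Wz_c$ contains no nonzero compact operator. Hence each of its tracial states induces one on the unital C\*-algebra $\mathcal Q$ generated by $T$ in the Calkin algebra.

The distributions of $A$ under tracial states of $\mathcal Q$ form a weak\* compact convex set $\mathcal S$ of measures on $I=[-\|A\|-1,\|A\|+1]$. By (U), $\mathcal S$ is disjoint from the compact convex set $\{\nu:0\le\nu\le(3/\delta)\,dt\}$. The Hahn–Banach theorem gives a real $f\in C(I)$ with
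$$\min_{\mu\in\mathcal S}\int f\,d\mu>\frac3\delta\int_If_+\,dt.$$
Replacing $f$ by a multiple of $f_+$, we may assume that $f\ge0$, that $\int_I f\,dt\le\delta$, and that $\int f\,d\mu\ge3$ for all $\mu\in\mathcal S$.

Choose a nonnegative integer-valued step function $\sum_j1_{I_j}$ lying between $f-2$ and $f$. Then $\sum_j|I_j|\le\delta$, and every normal tracial state of $\mathcal Wz_c$ is at least $1$ on $\sum_jE(I_j)z_c$. Comparison of centre-valued traces shows that $z_c$ is subequivalent to $\bigoplus_jE(I_j)z_c$ in a matrix algebra over $\mathcal Wz_c$.

Thus there are $v_j\in E(I_j)\mathcal Wz_c$ with $\sum_jv_j^*v_j=z_c$. Take $\xi_j=v_j\eta$, and approximate each $v_j^*$ strongly by polynomials. This proves (9).

*Step 2. Cutting off a finite-dimensional summand of $A$.* Inductively, let $\xi_j'$ be the component of $\xi_j$ orthogonal to $L_1,\dots,L_{j-1}$, and put $L_j=\overline{W^*(A)\xi_j'}$. These spaces are orthogonal and reduce $A$. We have $L_j\subset E(I_j)H$, and $\bigoplus_jL_j$ contains every $\xi_j$.

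Let $\Pi_m$ be the projection onto the span of the vectors $A^k\xi_j'$ with $k<m$, and put
$$A_m=\Pi_mA\Pi_m+(1-\Pi_m)A(1-\Pi_m).$$
On $L_j$, the operator $(1-\Pi_m)A\Pi_m$ has rank at most one. Subtracting the midpoint of $I_j$ from $A$ shows that its norm there is at most $|I_j|/2$. Hence $\|A_m-A\|_1\le\delta$.

Also $A_m\to A$ strongly and $\Pi_m\xi_j\to\xi_j$. For large $m$, therefore,
$$\Big\|(1-z_\infty)\eta-\sum_jp_j(A_m,B)\Pi_m\xi_j\Big\|<\varepsilon.\tag{10}$$
Fix such an $m$. Modify $A_m$ slightly on $\Pi_mH$ to obtain a self-adjoint $A'$ for which (10) still holds, $\|A'-A\|_1<2\delta$, and the eigenvalues of $A'|_{\Pi_mH}$ are simple eigenvalues of $A'$. Let $e_1,\dots,e_s$ be the corresponding eigenvectors. The projections onto $\mathbb Ce_l$ belong to $\mathcal W_1=W^*(A',B)$.

*Step 3. Choosing the vector.* The subspace $z_\infty H$ reduces $A'$ and $B$, and $A'=A$ there. So the central support $z$ of $z_\infty\in\mathcal W_1'$ satisfies $\mathcal W_1z\cong\mathcal Wz_\infty$.

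A properly infinite algebra has a dense set of cyclic vectors. Indeed, take isometries $w_k$ in it with $\sum_kw_kw_k^*=1$, and a dense sequence $(\zeta_k)$ in the unit ball. Then any vector $\zeta$ is the limit, as $r\to\infty$, of the cyclic vectors
$$\sum_{k\le r}w_kw_k^*\zeta+\sum_{k>r}2^{-k}w_k\zeta_{k-r}.$$

We can therefore choose $\xi'$ arbitrarily near $\xi$ such that $z\xi'$ is cyclic in $zH$ and $\langle\xi',e_l\rangle\ne0$ for all $l$. Then $\overline{\mathcal W_1\xi'}$ contains $z_\infty H$ and $\Pi_mH$. By (10), its distance from $\eta$ is less than $\varepsilon$. ∎

Now suppose that $T$ has (U), and let $\varepsilon>0$. Let $\lambda=\max\sigma(A)$, and choose a unit vector $e$ with $\|(A-\lambda)e\|<\varepsilon$. Let $A_0+iB_0$ be the compression of $T$ to $e^\perp$. Write $Be=\beta e+v$ with $v\perp e$.

By Lemma 4 there are $A_1+iB_1$ and $v_1\in e^\perp$ such that $v_1$ is cyclic for $W^*(A_1,B_1)$ and
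$$\|(A_1+iB_1)-(A_0+iB_0)\|_1<\varepsilon,\qquad\|v_1-v\|<\varepsilon.$$
On $\mathbb Ce\oplus e^\perp$, put
$$T'=\begin{pmatrix}\lambda+\varepsilon&0\\0&A_1\end{pmatrix}+i\begin{pmatrix}\beta&v_1^*\\v_1&B_1\end{pmatrix}.$$
Then $\|T'-T\|_1<7\varepsilon$. Since $\lambda+\varepsilon>\max\sigma(A_1)$, the projection onto $\mathbb Ce$ lies in $W^*(T')$. So do all the matrix corners displayed above, and hence $e$ is cyclic. A von Neumann algebra containing the projection onto a cyclic vector is $B(H)$. Thus $T'$ is irreducible, which proves (a).

### Part (b)

The algebras $C^*(1,A)$ and $C^*(1,B)$ contain Haar unitaries. For example, $\exp(2\pi i\varphi(A))$ is one, where $\varphi$ is the continuous distribution function of $A$.

By Avitzour's theorem [Av, §3], the reduced free product of two C\*-algebras with faithful tracial states, each containing a Haar unitary, has a unique tracial state. So $C^*(1,T)$ has a unique tracial state, and $W^*(T)$ is a II$_1$ factor.

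If both densities are bounded, Example 1 and Corollary 3 show that the reducible operator $T$ is a direct summand of each of its trace-class perturbations. Otherwise, uniqueness of the trace shows that $T$ or $-iT$ has (U), and part (a) applies.

### Part (c)

The right creation operators $r_1,r_2$ commute with $s_1,s_2$ modulo finite rank, and the Fock space is $\mathbb C\Omega\oplus\operatorname{ran}r_1\oplus\operatorname{ran}r_2$. So $c$ is unitarily equivalent to a finite-rank perturbation of $c^{(2)}\oplus0_{\mathbb C}$.

If $T'$ is a trace-class perturbation of $c^{(d)}\oplus F$, then $T'\oplus c^{(2k)}$ is therefore unitarily equivalent to a trace-class perturbation of $c^{(d+k)}$. Corollary 3 gives
$$m(\operatorname{Re}T',\operatorname{Im}T')+2k\ge d+k.$$
This proves the assertion for $d>k$.

If $d\le k$, the space of $c^{(d)}$ is generated as a $W^*(c)$-module by $k$ vectors $\xi_1,\dots,\xi_k$. Perturb $F$ slightly so that $\operatorname{Re}F$ has simple spectrum, with orthonormal eigenbasis $e_1,\dots,e_k$, and $\operatorname{Im}F$ has no zero entry in that basis. Then add
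$$i\varepsilon\sum_l(\xi_le_l^*+e_l\xi_l^*).$$
Since $s_1$ has no eigenvalues, the von Neumann algebra of the resulting operator contains the projection onto each $\mathbb Ce_l$. It consequently contains $B(\mathbb C^k)$, the operator $c^{(d)}\oplus0$, and each $\xi_le_l^*$. Thus $e_1$ is cyclic and the operator is irreducible. ∎
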